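\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{s}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ka}{\mathsf{a}}
\newcommand{\kb}{\mathsf{b}}
\renewcommand{\d}{\mathrm{d}}

\title{Percolation of thick points in 4D critical branching Brownian motion}
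\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the thick points of critical branching Brownian motion in $\R^4$ undergo a percolation transition. At scale $R$ the $a$-thick points have density at most $R^{-a+o(1)}$, yet for small $a>0$ they contain a connected set of diameter of order $R$. For $a>3$ they do not.

The proof goes through the log-correlated Gaussian field on $\R^d$, for which we determine exactly when this phenomenon occurs: the thick points contain unbounded paths in every dimension $d\ge3$, whereas they are totally disconnected when $d=2$. Paths were previously known to exist only in sufficiently high dimensions. We find them on a rough random surface, on which the field is the sum of a symmetric field and a positive drift.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

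This paper concerns the topology of the set of places where a critical branching Brownian motion in $\R^4$ spends an exceptionally long time. We show that this set has macroscopic connected components when the thickness parameter is small, although its density vanishes as a power of the size of the system.

\medskip
Berestycki, Hutchcroft and Jego \cite{BHJ} discovered that the thick points of this process have the multifractal spectrum of a log-correlated field. They proposed it as a four-dimensional counterpart of the theory surrounding planar Brownian motion and the planar Gaussian free field, and asked how far the parallel extends. They also observed that their estimates hint at a Gaussian field behind the square root of the thickness.

Counting exponents take the same form in all dimensions, so they cannot tell whether the four-dimensional geometry differs from the planar one. Connectivity can. In the plane, Aru, Papon and Powell \cite{APP} proved that the thick points of the free field are totally disconnected. In sufficiently high dimensions, Ding, Gwynne and Zhuang \cite{DGZ} proved that the thick points of the log-correlated Gaussian field contain an unbounded path. To our knowledge the low dimensions were left open. These include dimension four, where log-correlated fields arise from local models such as the membrane model \cite{Sch} and branching Brownian motion.

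\medskip
Our results are the following.
\begin{itemize}
\item In Theorem~\ref{T:bbm} we show that the thick points of 4D critical branching Brownian motion percolate up to a critical thickness $a_c\in(0,3]$. This transition occurs strictly before thick points disappear, which happens at $a=4$.
\item In Theorem~\ref{T:gauss} we show that the log-correlated Gaussian field on $\R^d$ has paths of thick points if and only if $d\ge3$.
\item In Proposition~\ref{P:planar} we show that a sum of independent symmetric fields on a surface has no crossing at a height proportional to the number of scales. Neither positive association nor any spatial symmetry is assumed.
\item In Proposition~\ref{P:coupling} we couple the occupation density of the branching process, one block of scales at a time, with the Gaussian field. This gives a rigorous, approximate form of the Gaussian picture suggested in \cite{BHJ}.
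\end{itemize}

\subsection{Setup}

\paragraph{Branching Brownian motion.} In \emph{critical branching Brownian motion of rate $q$}, particles perform independent Brownian motions in $\R^4$, split in two at rate $q/2$ and die at rate $q/2$. Under $\P$ the rate is $1$ and there is one initial particle, at the origin. We write $\zeta$ for the extinction time, so that $\P(\zeta>t)=2/(2+t)$, and $\cL(A)$ for the total time spent in $A$ by all particles. The set of \textbf{$a$-thick points} at scale $R$ is
\[
\cT_R(a)=\Bigl\{z\in\Z^4:\ \cL(B(z,1))\ge \frac a8(\log R)^2\Bigr\}.
\]
This is the normalisation of \cite{BHJ}, whose constant $m_1$ equals $1/4$. Let $\Delta_R(a)$ be the largest diameter of a nearest-neighbour connected subset of $\cT_R(a)$.

\paragraph{The log-correlated Gaussian field.} Let $h$ be the centred Gaussian distribution on $\R^d$, defined modulo constants, with covariance $\log(1/|x-y|)$. Fix the additive constant in any way, and let $h_\eps$ be the convolution of $h$ with a smooth compactly supported probability density rescaled to size $\eps$. A point $x$ is \textbf{$\alpha$-thick} if
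\[
\liminf_{\eps\to0}\frac{h_\eps(x)}{\log(1/\eps)}\ge\alpha .
\]

\medskip\noindent\textbf{Notational convention.} Balls are closed and paths are continuous. The letters $c,C$ denote positive constants, which may change from line to line and never depend on the scale.

\subsection{A percolation transition for branching Brownian motion}

\begin{theorem}[Percolation of thick points]\label{T:bbm}
There exist $a_*>0$ and $C<\infty$ with the following properties.
\begin{enumerate}
\item For every $a\le a_*$ and $\delta\in(0,1)$,
\[
\liminf_{R\to\infty}\P\bigl(\Delta_R(a)\ge\delta R\ \big|\ \zeta>R^2\bigr)\ge1-C\delta .
\]
\item For every $a,\eps>0$ we have $\P(\#\cT_R(a)\le R^{4-a+\eps}\mid\zeta>R^2)\to1$. In particular, if $a>3$ then $\Delta_R(a)/R\to0$ in conditional probability.
\end{enumerate}
\end{theorem}

Let $a_c$ be the supremum of those $a$ for which the limit inferior in the first part tends to $1$ as $\delta\to0$. The theorem says that $0<a_c\le3$.

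\paragraph{Context.} The first part is the main assertion. The second is a first moment bound, included to locate the transition. By \cite[Section 1.4]{BHJ} there are at least $R^{4-a+o(1)}$ thick points for every $a<4$. Thus for $3<a<4$ thick points are polynomially many but form no macroscopic cluster. We do not determine $a_c$, and we do not treat lattice branching random walk or the notion of thickness based on pioneers.

\subsection{The Gaussian field in every dimension}

\begin{theorem}[Paths of thick points]\label{T:gauss}
Let $\ell:\R\to\R^d$ parametrise a straight line at unit speed.
\begin{enumerate}
\item If $d\ge3$, there exists $\alpha_*=\alpha_*(d)>0$ such that, almost surely, for every $\eta>0$ there is a path $\gamma:\R\to\R^d$ of $\alpha_*$-thick points with $\|\gamma-\ell\|_\infty\le\eta$. The thickness bound holds uniformly on compact pieces of $\gamma$.
\item If $d=2$, then almost surely, for every $\eta>0$ there is a path $\gamma$ with $\|\gamma-\ell\|_\infty\le\eta$ on which $h_\eps/\log(1/\eps)\to0$. Consequently the set of points where this convergence fails is totally disconnected.
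\end{enumerate}
\end{theorem}

\paragraph{Context.} The first part was proved for sufficiently large $d$ in \cite{DGZ}. The second recovers the total disconnectedness of \cite{APP} without using conformal loop ensembles. The contrast between $d=2$ and $d\ge3$ has a classical counterpart for models with a single scale, where the third dimension strictly lowers the self-dual percolation threshold \cite{CR,DRRV}. Here a gain at one scale is of no use. We need a gain at a positive fraction of all scales, along one and the same path.

\begin{remark}
As pointed out in \cite{DGZ}, such a result has a consequence for the metric in which a path has length $\int e^{\xi h_\eps}$. Apply Theorem~\ref{T:gauss} to $-h$ and follow $\gamma$ by a self-avoiding lattice path of mesh $\eps$. This shows that the distance between two fixed balls is at most $\eps^{\xi\alpha_*+1-d-o(1)}$. So in every dimension $d\ge3$, for large $\xi$, this distance is smaller than $\eps$ by a power of $\eps$. In the plane this happens for no value of $\xi$ \cite{DGS}.
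\end{remark}

\subsection{Structure of the paper}

On a surface, a positive crossing and a negative crossing of a rectangle cannot cross each other. We show that, for a symmetric field, this leaves too little freedom for a crossing to be high. By duality there are then paths along which the field is close to zero. In $\R^3$ we use a small part of the randomness at each scale to decide how to bend a surface. The bending creates a positive drift at every point of the surface, and the rest of the field remains symmetric.

\begin{itemize}
\item Section~\ref{S:prelim} introduces the scales and the surfaces.
\item Section~\ref{S:planar} treats symmetric fields on a surface.
\item Section~\ref{S:gauss} constructs the drift and proves Theorem~\ref{T:gauss}.
\item Section~\ref{S:coupling} couples branching Brownian motion with the Gaussian field.
\item Section~\ref{S:bbm} proves Theorem~\ref{T:bbm}.
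\end{itemize}

Several ingredients come from earlier work. Refining a path by ever smaller detours is familiar from fractal percolation \cite{CCD}. Concentration of the best crossing level is used in place of positive association in \cite{MRV}. Our surfaces are random versions of the snowflakes of \cite{DT}. The decomposition of a tree by colouring its leaves is standard \cite{DW}. The stacks of Section~\ref{S:coupling} go back to \cite{DF}, and the bi-Laplacian field appears there for the same reason as in the divisible sandpile \cite{LMPU}.

\section{Preliminary observations on scales and surfaces}\label{S:prelim}

\subsection{Decomposition of the field}

The planar field is the restriction of the three-dimensional one, so we take $d\ge3$. Fix a radial $C^4$ function $\kk$ supported in the unit ball, with $\kk(0)=1$ and $\hat\kk(p)\asymp(1+|p|)^{-d-5}$. Such a function exists by \cite[Theorem 10.35]{Wen}. The Fourier transform of its restriction to $\R^3$ is of order $(1+|p|)^{-8}$.

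Let $X_{s,t}$ be Gaussian fields with covariance $\int_s^t\kk(e^u(x-y))\,\d u$, additive over adjacent intervals and independent over disjoint ones. Then $h$ is the sum of $X_{0,\infty}$ and a continuous function. Let $L\ge65$ be an odd integer, to be fixed in Lemma~\ref{L:deform}, and put
\[
r_n=L^{-n},\qquad f_n=X_{n\log L,(n+1)\log L}.
\]
The fields $f_n$ are independent and $C^1$. The covariance $\cc_n$ of $f_n$ has range $r_n$, and $f_n(r_n\,\cdot)$ has the law of $f_0$.

We group the scales into blocks. For a large integer $k$ we always write
\[
M=\lceil k^{2/3}\rceil,\qquad k'=k+M,\qquad F_k=f_k+\dots+f_{k'-1},\qquad \BB_k=B(0,L^k).
\]
With probability at least $1-e^{-k}$,
\begin{equation}\label{E:modulus}
|F_k(x)|\le k\quad\text{and}\quad|F_k(x)-F_k(y)|\le k^{0.6}\qquad\text{for all $x,y\in\BB_k$ with $|x-y|\le k^{20}r_{k'}$.}
\end{equation}
Also, almost surely and locally uniformly in $x$,
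\begin{equation}\label{E:interp}
\sup_{r_{k'}\le\eps\le r_k}|h_\eps(x)-X_{0,k\log L}(x)|=o(k).
\end{equation}
Both facts follow from the Borell--TIS inequality on small cells and a union bound over $e^{Ck}$ cells. The increments in \eqref{E:modulus} have variance $O(\log k)$, and the other variables have variance $O(M)$.

\subsection{Deformed surfaces}

Let $\Sigma\subset\R^3$ be a smooth properly embedded plane, with signed distance function $\sd$. We say that $\Sigma$ is \textbf{flat at scale $r$} if $\sd$ is smooth on $\{|\sd|<10r\}$ and satisfies $|\nabla^j\sd|\le r^{1-j}$ there for $j=2,3,4$. In that case $\Sigma\cap B(x,r)$ is, for each $x\in\Sigma$, a graph of small slope over the tangent plane at $x$.

Fix a smooth $\phi:\R^3\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]^3$ and supported in $(-1,1)^3$.

\begin{lemma}[One deformation]\label{L:deform}
There exist $\delta\in(0,1/32)$ and an odd integer $L\ge65$ such that the following holds. Let $\Sigma$ be flat at scale $r$, let $t\in\{-1,0,1\}^{\Z^3}$, and put $u=\sum_zt_z\phi(\cdot/r-z)$. Then $\Sigma'=\{\sd=\delta ru\}$ is flat at scale $r/L$, and there is a homeomorphism $\Psi:\Sigma\to\Sigma'$ with
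\[
|\Psi(x)-x|\le8\delta r,\qquad \tfrac12|x-y|\le|\Psi(x)-\Psi(y)|\le2|x-y| .
\]
Moreover $|\nabla(\sd-\delta ru)|\le2$ on $\{|\sd|<10r\}$.
\end{lemma}

\begin{proof}
Take $r=1$. We have $|u|\le8$ and $\|u\|_{C^4}\le C$. For small $\delta$, the function $\sd-\delta u$ has derivative at least $1/2$ in the direction $\nabla\sd$, and its derivatives of orders $1$ to $4$ are bounded by $2$. Hence each normal segment of $\Sigma$ meets $\Sigma'$ exactly once, at the point $\Psi(x)=x+\delta u(\Psi(x))\nabla\sd(x)$. This formula gives
\[
|(\Psi(x)-x)-(\Psi(y)-y)|\le C\delta\bigl(|x-y|+|\Psi(x)-\Psi(y)|\bigr),
\]
and the bounds on $\Psi$ follow.

By the implicit function theorem, $\Sigma'$ is a graph with $C^4$ norm at most $C$ in a ball of radius $c$ around each of its points. The distance to a $C^4$ surface is $C^4$ near the surface \cite[Lemma 14.16]{GT}. The proof shows that the size of the neighbourhood and the bounds on the derivatives depend only on $c$ and $C$. Changing the unit of length to $1/L$ multiplies the $j$th derivative by $L^{1-j}$, so $\Sigma'$ is flat at scale $1/L$ once $L$ is large.
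\end{proof}

We fix these values of $\delta$ and $L$ until the end of Section~\ref{S:gauss}, and keep $L$ afterwards. A surface $\Sigma_n$ is \textbf{of generation $n$} if it is obtained from a flat plane by deformations at scales $r_{n_0},\dots,r_{n-1}$, for some $n_0\le n$. We write $\Sigma_m$ for the intermediate surfaces, with $\Sigma_m$ equal to the plane for $m\le n_0$ and to $\Sigma_n$ for $m\ge n$. Thus $\Sigma_m$ is flat at scale $r_m$ for every $m\in\Z$. The deformations at scale $r_m$ and below move points by at most $16\delta r_m\le r_m/2$ in total.

\begin{lemma}[Charts]\label{L:chart}
There exists $A\ge1$ such that, for every surface $\Sigma$ of any generation, every $x\in\Sigma$ and every $\varrho>0$, there is an embedding $\chi:[-3,3]^2\to\Sigma$ with $\chi(0)=x$,
\[
A^{-1}|u-v|^2\le\frac{|\chi(u)-\chi(v)|}{\varrho}\le A|u-v|^{1/2}\qquad\text{and}\qquad\Sigma\cap B(x,\varrho/A)\subset\chi([-1,1]^2).
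\]
\end{lemma}

\begin{proof}
Choose $m$ with $r_{m+1}<\varrho\le r_m$, and let $\Psi:\Sigma_m\to\Sigma$ be the composition of the remaining deformations. Separating the first $j$ of them from the others gives
\[
2^{-j}|y-y'|-r_{m+j}\le|\Psi(y)-\Psi(y')|\le2^j|y-y'|+r_{m+j}\qquad(j\ge0).
\]
Write $|y-y'|=\eps r_m$. For $\eps\le1$, taking $L^{-j}\asymp\eps$ bounds the middle term above by $C\eps^{1/2}r_m$. Taking the least $j\ge1$ with $(2/L)^j\le\eps/2$ bounds it below by $c(\eps\wedge1)^2r_m$, for every $\eps$. Now compose $\Psi$ with the parametrisation of $\Sigma_m$ as a graph over a square of side $6\varrho/10$ centred at $\Psi^{-1}(x)$. The inclusion follows from the lower bound.
\end{proof}

The next lemma is the form of planar duality that we use.

\begin{lemma}[Detours]\label{L:detour}
Let $\Sigma$ be a surface of any generation, and let $D\subset\Sigma$ be a compact set whose connected components have diameter at most $\varrho$. Let $\gamma$ be a path in $\Sigma$, either defined on a compact interval or defined on $\R$ and tending to infinity at both ends. Then there is a path $\gamma'$ in $\Sigma\setminus D$ with $\|\gamma'-\gamma\|_\infty\le C\varrho$.
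\end{lemma}

\begin{proof}
Identify $\Sigma$ topologically with the plane, while measuring diameters in $\R^3$. Cover $D$ by the interiors of finitely many small closed discs in general position, centred in $D$. If the discs are small enough, the components of their union have diameter at most $2\varrho$. Otherwise a Hausdorff limit would give a connected subset of $D$ that is too large.

Fill in the holes of these components and keep the maximal sets. We obtain disjoint closed Jordan domains that contain $D$ in their interiors. Each component lies in the image of a chart at scale $2A\varrho$. This image is a topological disc, so it contains the filled component, whose diameter is therefore at most $C\varrho$.

Only finitely many excursions of $\gamma$ into the interiors of these domains meet $D$. Replace each by an arc of the boundary with the same endpoints, or by a constant boundary point if the excursion contains an end of $\gamma$.
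\end{proof}

We also record a simple observation. If the endpoints of a path are more than $k\varrho$ apart, then the path contains points $y_0,\dots,y_k$, in this order, with
\begin{equation}\label{E:chain}
|y_{l+1}-y_l|=\varrho\qquad\text{and}\qquad|y_l-y_{l'}|\ge\varrho\quad(l\ne l').
\end{equation}
Indeed, let $y_0$ be the starting point and let $y_{l+1}$ be the last point of the path in $B(y_l,\varrho)$.

\section{Symmetric fields on a surface}\label{S:planar}

\subsection{Statement of the result}

Let $\Sigma$ be a surface of any generation. Let $g_k,\dots,g_{k'-1}$ be independent $C^1$ random fields on $\R^3$, and put $S_m=g_m+\dots+g_{k'-1}$. We assume that the following hold for some constant $C_1$.
\begin{enumerate}
\item[(H1)] The fields $g_n$ and $-g_n$ have the same law. The restrictions of $g_n$ to sets at mutual distances at least $4r_n$ are independent.
\item[(H2)] For every ball of radius $r_n$, the supremum $U$ of $|g_n|+r_n|\nabla g_n|$ over the ball satisfies $\E e^{U^2/C_1}\le2$.
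\item[(H3)] If $T$ is a function of $S_m$ that is $1$-Lipschitz for the supremum norm, and $\tau$ is a median of $T$, then $\P(T\ge\tau+t)\le2e^{-t^2/(C_1M)}$ for all $t\ge0$.
\end{enumerate}
Put $A_1=3A^2$. For $x\in\Sigma$ define the crossing level
\[
T_m(x)=\sup_\gamma\,\min_\gamma S_m ,
\]
where $\gamma$ ranges over paths in $\Sigma\cap B(x,A_1r_m)$ from $B(x,r_m)$ to $\partial B(x,A_1r_m)$.

\begin{proposition}[No high crossings]\label{P:planar}
For all large $k$ and every $x\in\Sigma$,
\[
\P\bigl(T_k(x)\ge M^{3/4}\bigr)\le e^{-c\sqrt M}.
\]
The constant $c$ and the threshold for $k$ do not depend on $\Sigma$, and depend on the fields only through $C_1$.
\end{proposition}

The idea is that a high crossing must follow one of a short deterministic list of routes. On each of these routes there is a place where a whole range of scales fails to help it.

\subsection{Proof of Proposition~\ref{P:planar}}

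Let $\tau_m$ be the supremum over $x\in\Sigma$ of the smallest median of $T_m(x)$, and let $J=\lceil M^{1/3}\rceil$. By (H2) and a union bound,
\begin{equation}\label{E:supg}
\E\sup_{B(x,A_1r_m)}|g_n|\le C\sqrt{1+n-m}\qquad(n\ge m).
\end{equation}
Hence $\tau_m\le CJ^{3/2}$ when $m+J\ge k'$. We claim that, when $m+J<k'$,
\begin{equation}\label{E:recursion}
\tau_m\le\max\bigl\{C\sqrt{JM},\ \tau_{m+J}+C(\log J)^{3/2}\bigr\}.
\end{equation}
Iterating this at most $M/J$ times gives $\tau_k\le CM^{2/3}(\log M)^{3/2}$, and the proposition then follows from (H3). It remains to prove \eqref{E:recursion}.

\medskip\noindent\textbf{Step 1: Rectangles.}
Fix $x\in\Sigma$ and a chart $\chi$ at $x$ with $\varrho=Ar_m$. A path counted in $T_m(x)$ starts in $\chi([-1,1]^2)$ and leaves $\chi([-3,3]^2)$. In the chart it therefore contains a crossing from left to right of $[1,2]\times[-2,2]$, or a rotation of such a crossing by a multiple of $\pi/2$. We treat the first of these four cases, and call such a path a \emph{crossing}. Its diameter in $\R^3$ is at least $r_m$.

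For a crossing $\gamma$, let $\mathrm{Low}(\gamma)$ be the component of the bottom side in $([1,2]\times[-3,3])\setminus\gamma$. It does not meet the top side. If $\gamma$ and $\gamma'$ are disjoint crossings, then
\begin{equation}\label{E:nested}
\mathrm{Low}(\gamma)\subset\mathrm{Low}(\gamma')\qquad\text{or}\qquad\mathrm{Low}(\gamma')\subset\mathrm{Low}(\gamma).
\end{equation}
To see this, follow a vertical segment down from the top side, and suppose that it meets $\gamma'$ before $\gamma$. Then $\gamma'$ is connected to the top side off $\gamma$, so it avoids $\mathrm{Low}(\gamma)$. This gives the first inclusion.

Let $N=\lceil C_2J\rceil$, where $C_2$ will be chosen below. Consider the $N$ vertical segments $\{1+i/N\}\times[-3,3]$, for $1\le i\le N$. Subdivide each into pieces of length at most $cL^{-2J}$, so that the image of each piece has diameter at most $r_{m+J}$. Let $\Lambda$ be the set of endpoints of the pieces. For large $J$ we have $|\Lambda|\le L^{3J}$. The \emph{pattern} of a crossing $\gamma$ is the set $\Lambda\cap\mathrm{Low}(\gamma)$.

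\medskip\noindent\textbf{Step 2: High crossings have few possible patterns.}
For distinct $p,q\in\Lambda$, let $T_{p,q}$ be the supremum of $\min_\gamma S_m$ over crossings whose pattern contains $p$ but not $q$. Call the ordered pair $(p,q)$ \emph{forbidden} if $\P(T_{p,q}>0)\le1/2$.

At least one of $(p,q)$ and $(q,p)$ is forbidden. Suppose not. Since $S_m$ and $-S_m$ have the same law, there would be two events of probability greater than $1/2$:
\begin{itemize}
\item some crossing with $S_m>0$ has a pattern containing $p$ but not $q$;
\item some crossing with $S_m<0$ has a pattern containing $q$ but not $p$.
\end{itemize}
These events would intersect. The two crossings would then be disjoint, contradicting \eqref{E:nested}.

Let $\mathcal P$ be the deterministic family of patterns $U$ such that $U\times(\Lambda\setminus U)$ contains no forbidden pair. By the previous paragraph, $\mathcal P$ is totally ordered by inclusion. Therefore
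\[
|\mathcal P|\le|\Lambda|+1 .
\]
Apply (H3) to $T_{p,q}$ for each forbidden pair, and take a union bound. With probability at least $19/20$, every crossing with $\min_\gamma S_m>C\sqrt{JM}$ has its pattern in $\mathcal P$.

\medskip\noindent\textbf{Step 3: Each pattern meets an obstacle.}
Fix $U\in\mathcal P$. On the $i$th vertical segment, take the lowest point of $\Lambda\setminus U$, and let $x_i\in\Sigma$ be its image. A crossing with pattern $U$ meets the piece just below this point, so it passes within $r_{m+J}$ of $x_i$. It then contains a path counted in $T_{m+J}(x_i)$.

The points $x_i$ are at mutual distances at least $r_m/N^2$. Let $j$ be the least integer with $10r_{m+j}\le r_m/N^2$, so that $j\le C\log J$. Put
\[
V=\sup_{B(x,A_1r_m)}\sum_{m\le n<m+j}g_n,\qquad V_i=\sup_{B(x_i,A_1r_{m+J})}\sum_{m+j\le n<m+J}g_n .
\]
Every crossing $\gamma$ with pattern $U$ satisfies
\begin{equation}\label{E:obstacle}
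\min_\gamma S_m\le V+\min_{1\le i\le N}\bigl(V_i+T_{m+J}(x_i)\bigr).
\end{equation}

The sum defining $V_i$ is symmetric at $x_i$. By (H2), its expected oscillation over the ball is at most $C\sum_nr_{m+J}/r_n\le C$. Thus $\P(V_i\le C)\ge1/4$ for a suitable $C$. Since $V_i$ and $T_{m+J}(x_i)$ involve different scales, they are independent, and
\[
\P\bigl(V_i+T_{m+J}(x_i)\le\tau_{m+J}+C\bigr)\ge1/8 .
\]
By (H1), these $N$ events are independent. The probability that, for some $U\in\mathcal P$, none of them occurs is at most $(L^{3J}+1)(7/8)^N$. This is less than $1/20$ when $C_2$ is large.

Finally, \eqref{E:supg} gives $V\le C(\log J)^{3/2}$ with probability at least $9/10$. Over the four rectangles, the exceptional events have total probability at most $1/2$. Outside them, Step 2 and \eqref{E:obstacle} bound $T_m(x)$ by the right side of \eqref{E:recursion}. \qed

\section{A surface with positive drift (proof of Theorem~\ref{T:gauss})}\label{S:gauss}

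\subsection{Strategy of the proof}

The following proposition describes one block of scales. We first deduce Theorem~\ref{T:gauss} from it, and prove it in the rest of the section.

\begin{proposition}[One block]\label{P:block}
There exists $\alpha>0$ such that the following holds for all large $k$.
\begin{enumerate}
\item Let $\Sigma_k\subset\R^3$ be a surface of generation $k$. We can couple $F_k$ with a surface $\Sigma_{k'}$, obtained from $\Sigma_k$ by deformations at scales $r_k,\dots,r_{k'-1}$, so that with probability at least $1-e^{-k}$ every connected subset of
\[
\{x\in\Sigma_{k'}\cap\BB_k:\ F_k(x)\le\alpha M\}
\]
has diameter at most $k^2r_k$.
\item With probability at least $1-e^{-k}$, the same diameter bound holds for the set $\{x\in\R^2\cap\BB_k:|F_k(x)|\ge2M^{3/4}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:gauss} given Proposition~\ref{P:block}]
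Let $d\ge3$. By Euclidean invariance we may assume that $\ell$ lies in $\R^2\times\{0\}\subset\R^3\subset\R^d$. Take $k_0$ large and put $k_{i+1}=k_i'$. Start with $\Sigma_{k_0}=\R^2\times\{0\}$ and $\gamma_0=\ell$, and apply the first part of the proposition to each block in turn. The law of $F_{k_i}$ given the past does not depend on the past. So the blocks are independent, and we can extend the coupling to $h$.

With probability at least $1-2\sum_ie^{-k_i}$, the conclusion of the proposition and \eqref{E:modulus} hold for every block. Suppose that $\gamma_i\subset\Sigma_{k_i}$ has been defined. Transport it to $\Sigma_{k_{i+1}}$ by the deformations, and apply Lemma~\ref{L:detour}. We get a path $\gamma_{i+1}$ with
\[
\|\gamma_{i+1}-\gamma_i\|_\infty\le Ck_i^2r_{k_i},\qquad F_{k_i}>\alpha(k_{i+1}-k_i)\ \text{ on }\gamma_{i+1}\cap\BB_{k_i}.
\]
These paths converge uniformly to a path $\gamma$ with $\|\gamma-\gamma_i\|_\infty\le Ck_i^2r_{k_i}$.

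By \eqref{E:modulus}, on any compact piece of $\gamma$ and for all large $i$ we have $F_{k_i}\ge\alpha(k_{i+1}-k_i)-k_i^{0.6}$. Since $k_i^{0.6}=o(k_{i+1}-k_i)$, summing over $i$ and using \eqref{E:interp} shows that the points of $\gamma$ are $(\alpha/\log L)$-thick, uniformly on compact pieces. Letting $k_0\to\infty$ proves the first part.

For $d=2$, run the same argument in the undeformed plane, using the second part of the proposition. Then $|F_{k_i}|=o(k_{i+1}-k_i)$ on $\gamma$, and so $h_\eps/\log(1/\eps)\to0$ there. This holds simultaneously for a countable dense family of lines. Any two distinct points are separated by one of the resulting paths, which gives total disconnectedness.
\end{proof}

\subsection{Splitting a Gaussian variable}

We need to extract a bounded piece of information from a Gaussian variable while leaving a symmetric, well-concentrated remainder.

\begin{lemma}\label{L:label}
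For every $p\in(0,1)$ there exist $\mm>0$ and a pair $(\xi,t)$, where $\xi$ is standard Gaussian and $t\in\{-1,0,1\}$ satisfies $\P(t=0)=p$, with the following property. Given $t$, the law of $\xi-\mm t$ is symmetric, has Gaussian tails, and satisfies a logarithmic Sobolev inequality with a constant depending only on $p$.
\end{lemma}

\begin{proof}
Let $\varphi_\sigma$ be the centred Gaussian density of variance $\sigma^2$. Take $\sigma=1-p/2$ and $\mm^2=\sigma^2(1-\sigma^2)$. The inequality $\cosh y\le e^{y^2/2}$ gives $\frac12(\varphi_\sigma(x-\mm)+\varphi_\sigma(x+\mm))\le\varphi_1(x)/\sigma$. Hence
\[
\varphi_1(x)=\tfrac{1-p}2\,\varphi_\sigma(x-\mm)+\tfrac{1-p}2\,\varphi_\sigma(x+\mm)+p\,\varphi_*(x),
\]
where $\varphi_*$ is a symmetric density with $\varphi_1/2\le\varphi_*\le\varphi_1/p$. Let $t=1,-1,0$ indicate the component of this mixture. The logarithmic Sobolev inequality holds for Gaussian laws, and is preserved when the density is multiplied by a function bounded above and below \cite[Chapter 5]{Led}.
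\end{proof}

We fix $p=(10L^3)^{-2}$ and call $t$ the \emph{label} of $\xi$.

\subsection{The construction}

Take independent copies $(\xi_{n,z},t_{n,z})$ of this pair, for $k\le n<k'$ and $z\in\Z^3$. Let $\Sigma_{n+1}$ be the deformation of $\Sigma_n$ at scale $r_n$ given by the labels $(t_{n,z})_z$. We now build the field $f_n$ on $\R^3$. Since $n$ is fixed, we rescale so that $r_n=1$ and mostly omit it from the notation.

Split $\Z^3$ into the eight classes modulo $2$, numbered $l=1,\dots,8$. Within a class, the functions $\phi_z=\phi(\cdot-z)$ have disjoint supports. Let $\sd_0$ be the signed distance to $\Sigma_n$, and put
\[
u_l=\sum_{z\text{ in class }l}t_z\phi_z,\qquad\sd_l=\sd_{l-1}-\delta u_l .
\]
Thus $\Sigma_{n+1}=\{\sd_8=0\}$. For $z$ in class $l$, define
\[
\psi_z=\theta\,\phi_z\,\sd_{l-1}\quad\text{if }|\sd_0(z)|\le5,\qquad\psi_z=0\quad\text{otherwise},
\]
where $\theta>0$ is a small constant. The function $\psi_z$ depends only on labels from earlier scales and earlier classes.

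Flatness gives $\|\psi_z\|_{H^4}\le C\theta$. On $\R^3$ we have $\hat\cc_n(p)\ge c(1+|p|)^{-8}$, so the Cameron--Martin norm of $f_n$ is at most a constant times the $H^4$ norm. As the supports within a class are disjoint, $\sum_za_z\psi_z$ has Cameron--Martin norm at most $C\theta\|a\|_{\ell^2}$ when $z$ ranges over one class. By duality, we can fix $\theta$ so small that
\[
\cc_{n,l}(x,y)=\tfrac18\,\cc_n(x-y)-\sum_{z\text{ in class }l}\psi_z(x)\psi_z(y)
\]
is always positive semidefinite. This kernel vanishes when $|x-y|\ge4$.

Given all the pairs $(\xi,t)$, let $\tilde f_{n,l}$ be independent centred Gaussian fields with covariances $\cc_{n,l}$, and set
\[
f_n=\sum_{l=1}^8\Bigl(\tilde f_{n,l}+\sum_{z\text{ in class }l}\xi_z\psi_z\Bigr).
\]
Conditionally on all earlier scales and classes, the $l$th term is centred Gaussian with covariance $\cc_n/8$. Hence the fields $f_n$ are independent and have the correct law. If $d>3$, we extend them to $\R^d$ by sampling from their conditional law.

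We decompose
\[
f_n=D_n+g_n,\qquad D_n=\mm\sum_zt_z\psi_z .
\]

\begin{lemma}[The remainder is symmetric]\label{L:remainder}
Conditionally on all the labels, the fields $g_n$ are independent and satisfy (H1)--(H3), with a constant $C_1$ that does not depend on the labels or on $k$.
\end{lemma}

\begin{proof}
Given the labels, the functions $\psi_z$ are deterministic, and
\[
g_n=\sum_l\tilde f_{n,l}+\sum_z(\xi_z-\mm t_z)\psi_z
\]
is a sum of independent symmetric terms with range at most $4r_n$. This gives (H1).

Each $\tilde f_{n,l}$ becomes a copy of $f_n/\sqrt8$ after adding an independent centred field. So Jensen's inequality transfers the Gaussian tail of the local $C^1$ norm of $f_n$ to $\tilde f_{n,l}$. Only boundedly many $\psi_z$ meet a given ball of radius $r_n$, and (H2) follows.

Expand the fields $\tilde f_{n,l}$ as series in independent standard Gaussian variables. Then $S_m(x)$ is a linear combination of independent variables that satisfy a common logarithmic Sobolev inequality. The squares of the coefficients sum to $\sum_n\cc_n(0)\le M\log L$. A function $T$ as in (H3) is therefore a $C\sqrt M$-Lipschitz function of these variables. Tensorisation and Herbst's argument \cite[Chapter 5]{Led} give (H3).
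\end{proof}

Let $z_n(x)$ be the point $z\in\Z^3$ with $x/r_n\in z+[-\frac12,\frac12)^3$.

\begin{lemma}[The drift is positive]\label{L:drift}
For every $x\in\Sigma_{k'}$ and $k\le n<k'$,
\[
D_n(x)\ge\frac{\mm\theta\delta}2\Bigl(t_{n,z_n(x)}^2-\frac14\Bigr).
\]
\end{lemma}

\begin{proof}
Rescale again so that $r_n=1$. We have $|\sd_0(x)|\le1$, so $\psi_z=\theta\phi_z\sd_{l-1}$ whenever $z$ is in class $l$ and $\phi_z(x)\ne0$. Summing the identities $\sd_l^2=\sd_{l-1}^2-2\delta u_l\sd_{l-1}+\delta^2u_l^2$ gives, at the point $x$,
\[
D_n=\mm\theta\sum_{l=1}^8u_l\sd_{l-1}=\frac{\mm\theta}{2\delta}\Bigl(\sd_0^2-\sd_8^2+\delta^2\sum_{l=1}^8u_l^2\Bigr).
\]
The point $x$ is within $16\delta/L$ of $\Sigma_{n+1}$, so $|\sd_8(x)|\le32\delta/L\le\delta/2$. If $l$ is the class of $z_n(x)$, then $u_l(x)=t_{z_n(x)}$. The claim follows.
\end{proof}

This is a discrete It\^o formula. The surface is the zero set of a martingale, and the drift on it comes from the quadratic variation.

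\subsection{Proof of Proposition~\ref{P:block}}

Put $\alpha=\mm\theta\delta/24$. Call $x$ \emph{unlucky} if more than $M/2$ of the labels $t_{n,z_n(x)}$, for $k\le n<k'$, are zero. By Lemma~\ref{L:drift}, $\sum_nD_n\ge3\alpha M$ at every point of $\Sigma_{k'}$ that is not unlucky. At such a point, $F_k<2\alpha M$ implies $-\sum_ng_n>\alpha M\ge M^{3/4}$.

Tile $\R^3$ by cubes of side $r_k/2$. In each cube $Q$ that meets $\Sigma_{k'}$, choose a point $x_Q\in\Sigma_{k'}$ as a function of the labels. We define two kinds of bad cubes.
\begin{itemize}
\item $Q$ is \emph{of the first kind} if there is an unlucky point within $(A_1+1)r_k$ of $Q$. Since $L$ is odd, the cubes defining $z_n(x)$ are nested, so there are at most $CL^{3M}$ sequences $(z_n(x))_n$ to consider. The probability is at most $CL^{3M}2^Mp^{M/2}\le e^{-M}$.
\item $Q$ is \emph{of the second kind} if it meets $\Sigma_{k'}$ and $T_k(x_Q)\ge M^{3/4}$ for the fields $-g_n$ on $\Sigma_{k'}$. By Lemma~\ref{L:remainder} and Proposition~\ref{P:planar}, the conditional probability given the labels is at most $e^{-c\sqrt M}$.
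\end{itemize}

Suppose that the conclusion of the first part fails. The set $\{F_k<2\alpha M\}$ is open, so its intersection with $\Sigma_{k'}$ contains a path that starts in $\BB_k$ and whose endpoints are more than $k^2r_k$ apart. Apply \eqref{E:chain} with $\varrho=10A_1r_k$, and let $Q_0,\dots,Q_{k-1}$ be the cubes containing $y_0,\dots,y_{k-1}$. Each of them is bad, so at least $k/2$ are of the same kind.

For cubes this far apart, the events of the first kind are independent, and those of the second kind are conditionally independent given the labels. There are at most $e^{Ck}$ possible sequences of cubes. The probability of failure is thus at most $e^{Ck}e^{-ck\sqrt M}\le e^{-k}$.

For the second part, note that $F_k$ has constant sign on a connected subset of $\{|F_k|\ge2M^{3/4}\}$. Repeat the argument in the flat plane with $g_n=\pm f_n$, using only cubes of the second kind. \qed

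\section{Gaussian approximation of branching Brownian motion}\label{S:coupling}

We work in $\R^4$ from now on.

\subsection{Statement of the result and preliminary steps}

\paragraph{Backbones.} Consider a critical branching Brownian motion of rate $q'$, and let $q<q'$. Colour each leaf independently with probability $(q/q')^2$. The probability $\pi$ that some leaf is coloured solves $2\pi=(q/q')^2+2\pi-\pi^2$, so $\pi=q/q'$. The \emph{backbone} is the union of the ancestral lines of the coloured leaves.

Condition on the backbone being nonempty. A backbone particle then splits into two backbone particles at rate $q'\pi/2=q/2$, and ends in a coloured leaf at the same rate. It emits an uncoloured subtree at rate $q'(1-\pi)=q'-q$. In an uncoloured subtree, particles split at rate $(q'-q)/2$ and die at rate $(q'+q)/2$. In particular, the backbone is a critical branching Brownian motion of rate $q$, and the colouring can be iterated.

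Let $\nu$ be a finite measure. Start independent uncoloured subtrees from the points of a Poisson process of intensity $(q'-q)\nu$. We call their total occupation measure $\nu'$ the \textbf{$(q,q')$-successor} of $\nu$. Its mean has density $(q'-q)\,G_q*\nu$, where $G_q$ is the Green function of $q-\frac12\Delta$. We use the standard estimates
\begin{equation}\label{E:green}
G_q(z)\asymp|z|^{-2}(1+\sqrt q|z|)^{1/2}e^{-\sqrt{2q}|z|},\qquad|\nabla\log G_q(z)|\le C(|z|^{-1}+\sqrt q).
\end{equation}

\paragraph{Good points.} Put $q_k=r_k^{-2}$. We control a measure $\nu$ at level $k$ through the two functions
\[
Y=\ka_k*\nu,\quad\ka_k(z)=G_{q_k}(|z|\vee k^{-5}r_k),\qquad\quad
N=\kb_k*\nu,\quad\kb_k(z)=\frac{\mathbf 1_{\{|z|\le2k^{-5}r_k\}}}{(|z|\vee k^{-5}r_{k'})^2}.
\]
The function $Y$ is a smoothed density of $\nu/q_k$, and $N$ measures the singular contribution of nearby particles. By \eqref{E:green}, $\log Y$ is Lipschitz with constant $Ck^5/r_k$.

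Fix $\beta>0$. A point $x$ is \textbf{$k$-good} for $\nu$ if, for all $y,y'\in B(x,k^{10}r_k)$,
\begin{equation}\label{E:good}
Y(y)\ge\beta^2k^2,\qquad Y(y')\le(1+k^{-1/8})Y(y),\qquad N(y')\le k^{-1/4}Y(y).
\end{equation}
Let $\cN$ be the set of points within $k^6r_k$ of a $k$-good point of $B(0,2)$. Let $\nu'$ be the $(q_k,q_{k'})$-successor of $\nu$, and put $Y'=\ka_{k'}*\nu'$ and $N'=\kb_{k'}*\nu'$.

\begin{proposition}[Gaussian approximation]\label{P:coupling}
There exists $\kappa>0$ such that, for all $\beta,\eta>0$, the following holds for all large $k$. If $\nu(\R^4)\le e^kq_k$, then $\nu'$ can be coupled with $F_k$ and a finite random set $\cD$ so that, with probability at least $1-Ce^{-k}$:
\begin{enumerate}
\item For all $x\in\cN$, we have $Y'(x)=(1+O(k^{-0.15}))Y(x)$ and $N'(x)\le k^{-0.3}Y(x)$.
\item For all $x\in\cN$ at distance at least $r_k$ from $\cD$,
\[
Y'(x)\ge(1-k^{-4})Y(x)+\sqrt{Y(x)}\,\bigl(\kappa F_k(x)-\eta M\bigr).
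\]
\item The components of the closed $k^3r_k$-neighbourhood of $\cD$ have diameter at most $3k^4r_k$.
\end{enumerate}
\end{proposition}

The second part says that, away from a sparse set of defects, $\sqrt Y$ increases by at least $\kappa F_k/2$ up to a small error.

For the rest of this section we rescale space and time so that $r_{k'}=q_{k'}=1$. We write $r=L^M$ and $q=r^{-2}$ for the new values of $r_k$ and $q_k$. The functions $Y,N,Y',N'$ are unaffected, apart from the change of variable. We begin with a concentration estimate.

\begin{lemma}\label{L:bernstein}
Let $C_0$ be a constant, let $e^{-C_0M}\le q\le1/2$, and let $\nu'$ be the $(q,1)$-successor of $\nu$. If $0\le\varphi(z)\le C_0G_1(|z|\vee e^{-C_0M})$, then for all $t\ge1$,
\[
\P\Bigl(\bigl|\langle\nu',\varphi\rangle^{1/2}-(\E\langle\nu',\varphi\rangle)^{1/2}\bigr|\ge C\sqrt{Mt}\Bigr)\le2e^{-t}.
\]
\end{lemma}

\begin{proof}
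Let $v=G_q*\varphi$. The resolvent identity gives $G_q*G_1\le2G_q$, and hence $v\le C\min(M,G_q)$. Put $\Lambda(z)=|z|^{-2}(1+\sqrt q|z|)^{1/2}$. By \eqref{E:green} and the triangle inequality,
\[
G_q(x-y)G_q(y-z)\le CG_q(x-z)\bigl(\Lambda(x-y)+\Lambda(y-z)\bigr).
\]
Since $\|\Lambda*v\|_\infty\le CM$, it follows that $G_q*v^2\le CMv$. Clearly also $G_q*(\varphi v)\le CMv$.

Let $n!\,m_n(z)$ be the $n$th moment of the integral of $\varphi$ against the occupation measure of one subtree started at $z$. Then $m_1=v$ and, for $n\ge2$,
\[
m_n=G_q*\Bigl(\varphi\,m_{n-1}+\frac{1-q}2\sum_{i=1}^{n-1}m_im_{n-i}\Bigr).
\]
By induction and comparison with the Catalan numbers, $m_n\le(CM)^{n-1}v$. The $n$th cumulant of the Poisson sum $\langle\nu',\varphi\rangle$ is $(1-q)\,n!\,\langle\nu,m_n\rangle$, which is at most $n!\,(CM)^{n-1}\E\langle\nu',\varphi\rangle$. The lemma now follows from Bernstein's inequality.
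\end{proof}

\subsection{Proof of Proposition~\ref{P:coupling}}

In this proof an event is \emph{likely} if it fails with probability at most $Ce^{-k}$. Let $\cN^+$ be the $k^6r$-neighbourhood of $\cN$. It is covered by $e^{Ck}$ unit cubes, and each of its points lies deep inside a ball on which \eqref{E:good} holds. For a unit lattice cube $Q$, let $Y_Q$ be the value of $Y$ at its centre. Let $n_Q$ be the number of \emph{events}, meaning splits and deaths, that occur in $Q$ in the forest defining $\nu'$. By Markov's inequality, it is likely that $\nu'(\R^4)+\sum_Qn_Q\le e^{Ck}$.

We use Freedman's inequality in the following form. If a martingale $\mathcal R$ starts at $0$ and has jumps bounded by $b$, then
\begin{equation}\label{E:freedman}
\P\bigl(|\mathcal R_\infty|\ge t,\ \langle\mathcal R\rangle_\infty\le V\bigr)\le2\exp\bigl(-t^2/(2V+2bt)\bigr).
\end{equation}

\medskip\noindent\textbf{Step 1: First order estimates.}
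Let $\varphi$ be either $\ka_{k'}$ or the indicator of the unit cube centred at $0$. In both cases $\int\varphi=1-O(k^{-10})$. We claim that
\begin{equation}\label{E:kernels}
(1-Ck^{-10})\ka_k\le G_q*\varphi\le(1+Ck^{-10})\ka_k+C\kb_k,\qquad G_q*\kb_{k'}\le CMk^{-10}(\ka_k+\kb_k).
\end{equation}
Indeed, $\ka_k*\varphi=(1+O(k^{-10}))\ka_k$, because $\log\ka_k$ is $Ck^5/r$-Lipschitz and $\varphi$ has exponential tails. The difference $G_q-\ka_k$ lies between $0$ and $C|z|^{-2}\mathbf 1_{\{|z|\le k^{-5}r\}}$. Its convolution with $\varphi$ is at most $C\kb_k$ on the support of $\kb_k$, and at most $Ce^{-|z|/2}\le k^{-10}\ka_k$ elsewhere. For the last inequality, note that $\kb_{k'}$ has mass $O(k^{-10})$ and is supported in $B(0,2k^{-5})$. So $G_q*\kb_{k'}$ is at most $Ck^{-10}G_q$ outside $B(0,4k^{-5})$, and at most $CM$ inside.

By \eqref{E:good} and \eqref{E:kernels}, on $\cN^+$ the means of $Y'$ and $\nu'(Q)$ are $(1+O(k^{-1/4}))Y$, and the mean of $N'$ is at most $k^{-9}Y$. Apply Lemma~\ref{L:bernstein} with $t=k\log k$, at all points of a grid with $e^{Ck}$ points. The square roots deviate by at most $k^{0.84}$, while $\sqrt Y\ge\beta k$.

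To pass from the grid to all points, use the Lipschitz bound on $\log Y'$. For $N'$, use a grid finer than the cutoff of $\kb_{k'}$, and replace this kernel by a constant multiple with a slightly larger support. This proves the first part of the proposition.

Finally, $n_Q-\nu'(Q)$ is the final value of a martingale with predictable quadratic variation $\nu'(Q)$. By \eqref{E:freedman} it is therefore likely that
\begin{equation}\label{E:counts}
\nu'(Q)=(1+O(k^{-0.15}))Y_Q,\qquad n_Q=(1+O(k^{-0.15}))Y_Q\qquad\text{for all $Q$ meeting $\cN^+$.}
\end{equation}

\medskip\noindent\textbf{Step 2: The noise comes from the events.}
Attach to each cube $Q$ a stack of independent signs $\epsilon_{Q,1},\epsilon_{Q,2},\dots$ of mean $-q$. Give the roots of the forest independent uniform birth times in $[0,1]$. Construct the forest by declaring the $l$th event in $Q$ to be a split if $\epsilon_{Q,l}=1$ and a death otherwise. Put
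\[
\sigma_Q=\sum_{l\le n_Q}(\epsilon_{Q,l}+q).
\]

Let $\mathbb G$ be the set of points of $k^{-10}\Z^4$ within distance $1$ of $\cN$. For $x\in\mathbb G$, let $v=(G_q*\ka_{k'})(\cdot-x)$ and let $v_Q$ be the average of $v$ over $Q$. We have $v\le C\log k$. On $B(x,3)$ we have $v^2+|\nabla v|^2\le C\ka_{k'}(\cdot-x)$. At distance $\rho\ge1$ from $x$ we have $v+\rho|\nabla v|\le C\rho^{-2}e^{-\rho/r}$. In particular,
\begin{equation}\label{E:vQ}
v_Q\le C,\qquad\sum_Qv_Q^2\le CM .
\end{equation}

Apply It\^o's formula to the sum of $v$ over the living particles. Since $(q-\frac12\Delta)v=\ka_{k'}(\cdot-x)$, we get
\[
Y'(x)=\sum_{\text{roots}}v+\sum_{\text{particles}}\int\nabla v\cdot\d B+\sum_{\text{events}}\epsilon\,v+q\langle\nu',v\rangle ,
\]
where $\epsilon$ is the sign of the event. Hence
\begin{equation}\label{E:decomp}
Y'(x)=\E Y'(x)+\sum_Qv_Q\sigma_Q+\mathcal R(x),
\end{equation}
where $\mathcal R(x)$ is the final value of a martingale with jumps at most $C\log k$. Its predictable quadratic variation is at most
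\[
\langle\nu,v^2\rangle+\sum_Q\int_Q\bigl(|\nabla v|^2+2(v-v_Q)^2+2q^2v_Q^2\bigr)\d\nu' .
\]
The first term is at most $C(\log k)\,\E Y'(x)$. In the second, $B(x,3)$ contributes at most $CY'(x)$, and the rest of $B(x,k^2r)$ contributes at most $CY(x)$ by \eqref{E:counts}. Beyond that ball, $v$ and $\nabla v$ are $O(e^{-k^2})$, and the contribution is negligible. So on likely events the quadratic variation is at most $CY(x)\log k$ for all $x\in\mathbb G$. By \eqref{E:freedman}, it is likely that
\begin{equation}\label{E:R}
|\mathcal R(x)|\le k^{0.6}\sqrt{Y(x)}\qquad\text{for all }x\in\mathbb G .
\end{equation}

\medskip\noindent\textbf{Step 3: The Gaussian field.}
Let
\[
m_Q=\lceil(1+k^{-1/9})Y_Q\rceil,\qquad\bar\sigma_Q=\sum_{l\le m_Q}(\epsilon_{Q,l}+q).
\]
The variables $\bar\sigma_Q$ are independent. Couple the stacks with a white noise $W$, independently over cubes, so that $\bar\sigma_Q$ is an increasing function of $W(Q)$.

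Define $F_k=K*W$, where $\hat K$ is the square root of the spectral density of $F_k$. In our units,
\[
\hat K(p)^2=|p|^{-4}\int_{|p|}^{r|p|}w^3\hat\kk(w)\,\d w .
\]
Put $\kappa=2(\int_0^\infty w^3\hat\kk(w)\,\d w)^{-1/2}$. For $1/r\le|p|\le1$, both $\kappa\hat K(p)$ and the Fourier transform of $G_q*\ka_{k'}$ are equal to
\[
2|p|^{-2}\bigl(1+O(|p|+(r|p|)^{-1}+k^{-10})\bigr).
\]
Outside this range, their squared $L^2$ norms are $O(\log k)$. Replacing $v$ by its cube averages, and discarding the cubes at distance more than $k^2r$ from $x$, changes it by $O(1)$ in $L^2$. Write $Q\sim x$ for the cubes that are kept. Then $\sum_{Q\sim x}v_QW(Q)-\kappa F_k(x)$ is a centred Gaussian variable of variance $O(\log k)$. It is therefore likely that
\begin{equation}\label{E:gaussian}
\Bigl|\sum_{Q\sim x}v_QW(Q)-\kappa F_k(x)\Bigr|\le k^{0.6}\qquad\text{for all }x\in\mathbb G .
\end{equation}

Define the error and the set of defects by
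\[
E(x)=\sum_{Q\sim x}v_Q\Bigl(W(Q)-\frac{\sigma_Q}{\sqrt{Y(x)}}\Bigr),\qquad\cD=\{x\in\mathbb G:E(x)\ge\eta M/2\}.
\]
By \eqref{E:kernels}, $\E Y'(x)\ge(1-Ck^{-10})Y(x)$. Together with \eqref{E:decomp}--\eqref{E:gaussian}, this gives
\[
Y'(x)\ge(1-Ck^{-10})Y(x)+\sqrt{Y(x)}\,\bigl(\kappa F_k(x)-\eta M/2-Ck^{0.6}\bigr)\qquad(x\in\mathbb G\setminus\cD).
\]
Moving to a nearest point of $\mathbb G$ changes $Y'$ by a factor $1+O(k^{-5})$ and $Y$ by a factor $1+O(1/r)$. It changes $F_k$ by at most $k^{0.6}$, by \eqref{E:modulus}. Since $k^{0.6}=o(M)$, the second part of the proposition follows.

\medskip\noindent\textbf{Step 4: The defects are sparse.}
Put $\varrho=k^3r$. If the third part fails, we apply \eqref{E:chain} with step $3\varrho$ and choose a defect within $\varrho$ of each point. This gives $x_1,\dots,x_k\in\cD$ with mutual distances at least $\varrho$ and consecutive distances at most $5\varrho$. There are at most $e^{C_3kM}$ such sequences in $\mathbb G$, for some constant $C_3$.

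Fix one sequence. The families $\{Q:Q\sim x_l\}$ are disjoint. Write $\sum_lE(x_l)=E_1+E_2$, where
\[
E_1=\sum_l\sum_{Q\sim x_l}v_Q\Bigl(W(Q)-\frac{\bar\sigma_Q}{\sqrt{Y(x_l)}}\Bigr),\qquad E_2=\sum_l\sum_{Q\sim x_l}v_Q\,\frac{\bar\sigma_Q-\sigma_Q}{\sqrt{Y(x_l)}},
\]
and $v_Q$ refers to the point $x_l$. If all the $x_l$ are defects, then $E_1$ or $E_2$ is at least $\eta kM/4$.

The brackets in $E_1$ are independent, centred and uniformly sub-Gaussian. By \eqref{E:good}, $m_Q/Y(x_l)\to1$ and $m_Q\to\infty$ uniformly. So the central limit theorem and the monotone coupling show that the brackets tend to $0$ in probability, uniformly. Their log-Laplace transforms are therefore at most $o(1)\lambda^2$ for $\lambda$ in any fixed bounded interval. By \eqref{E:vQ}, for each fixed $\lambda>0$,
\[
\P(E_1\ge\eta kM/4)\le\exp\bigl(-\lambda\eta kM/4+o(kM)\bigr).
\]
We choose $\lambda=8C_3/\eta$.

For $E_2$, condition on the forest and assume that \eqref{E:counts} holds. Then $0\le m_Q-n_Q\le Ck^{-1/9}Y(x_l)$, and $\bar\sigma_Q-\sigma_Q$ is a sum of $m_Q-n_Q$ unused entries of the stack. These entries are still independent and centred. By Hoeffding's inequality and \eqref{E:vQ}, the conditional probability that $E_2\ge\eta kM/4$ is at most $\exp(-c\eta^2k^{1/9}kM)$.

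A union bound over the sequences shows that the third part is likely. \qed

\section{Thick points of branching Brownian motion (proof of Theorem~\ref{T:bbm})}\label{S:bbm}

\subsection{Strategy of the proof}

The first part of the theorem follows from an estimate without conditioning.

\begin{proposition}\label{P:positive}
There exist $a_1,c>0$ such that, for all large $R$ and every starting point of the initial particle, $\Delta_R(a_1)\ge R$ with probability at least $cR^{-2}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:bbm}, first part, given Proposition~\ref{P:positive}]
Take $a_*=a_1/2$. For large $R$ we have $\cT_{\delta R}(a_1)\subset\cT_R(a_*)$. Condition on the particles alive at time $R^2/2$, and let $n$ be their number. If $n\le\delta R^2$, then $\zeta>R^2$ has conditional probability at most $4\delta$. If $n>\delta R^2$, apply the proposition at scale $\delta R$ to the descendants of each particle. Adding particles only increases the occupation measure, so $\Delta_R(a_*)<\delta R$ has conditional probability at most $(1-c(\delta R)^{-2})^n\le e^{-c/\delta}$. Hence
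\[
\P\bigl(\Delta_R(a_*)<\delta R,\ \zeta>R^2\bigr)\le\P(\zeta>R^2/2)\,(4\delta+e^{-c/\delta})\le C\delta\,\P(\zeta>R^2).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{P:positive}}

Move the starting point to the origin, and rescale space by $1/R$ and time by $1/R^2$. The process now has rate $R^2$. Put $\eta=\kappa\alpha/4$ and $\beta=\kappa\alpha/6$. Let $k_0$ be a large constant, let $k_{i+1}=k_i'$, and let $I$ be the largest index with $r_{k_{I+1}}\ge1/R$. Thus $k_I\sim\log R/\log L$.

Iterating the colouring of Section~\ref{S:coupling} gives nested backbones of rates $q_{k_0}<\dots<q_{k_I}<R^2$, the last being the whole process. Let $\nu_0$ be the occupation measure of the first backbone. Let $\nu_{i+1}$ be the occupation measure of the subtrees that are grafted, at the next stage, onto the part counted by $\nu_i$. Then $(\nu_i)_{0\le i\le I+1}$ is a Markov chain in which each measure is a successor of the previous one. The occupation measure of the whole process is at least $\nu_{I+1}$.

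\medskip\noindent\textbf{Step 1: The first backbone.}
Let $\nu^*$ be Lebesgue measure on $B(0,3)$ multiplied by $4\beta^2k_0^2q_{k_0}$. For this measure, on $B(0,2)$, we have $Y=(1+O(k_0^{-10}))4\beta^2k_0^2$ and $N\le Ck_0^{-10}Y$. Bounding $\kb_{k_0}$ by a continuous kernel, we see that every point of the segment $\gamma_0=[-1,1]\times\{0\}^3$ is $k_0$-good for all measures in some weak neighbourhood of $\nu^*$. We may assume that these measures have mass at most $2\nu^*(\R^4)$.

The first backbone is nonempty with probability $q_{k_0}R^{-2}$. In that case its law does not depend on $R$. With positive probability it consists of a single Brownian path whose duration is close to $\nu^*(\R^4)$. By the support theorem, the occupation measure of such a path lies in the above neighbourhood with positive probability.

We condition from now on on such a value of $\nu_0$. It suffices to prove that the rest of the construction succeeds with probability at least $1/2$. Since $\nu_i(\R^4)/q_{k_i}$ is a supermartingale, it exceeds $e^{k_i}$ with probability at most $Ck_0^2e^{-k_i}$.

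\medskip\noindent\textbf{Step 2: The induction.}
Let $\Sigma_{k_0}=\R^2\times\{0\}^2$. Fix $i<I$, write $k=k_i$, and suppose that we have a surface $\Sigma_k$ and a path $\gamma_i\subset\Sigma_k\cap B(0,2)$ of points that are $k$-good for $\nu_i$.

Sample $F_k$. Given $F_k$, sample $\nu_{i+1}$ as in Proposition~\ref{P:coupling} and, independently, $\Sigma_{k'}$ as in Proposition~\ref{P:block}. This gives $\nu_{i+1}$ the correct conditional law. Except with probability $Ce^{-k}$, the conclusions of both propositions and \eqref{E:modulus} hold. We then modify the path in three stages.
\begin{itemize}
\item Transport $\gamma_i$ to $\Sigma_{k'}$. This moves it by at most $r_k$.
\item Use Lemma~\ref{L:detour} to avoid the $k^3r_k$-neighbourhood of $\cD$. This moves it by at most $Ck^4r_k$.
\item Use Lemma~\ref{L:detour} again to avoid $\{F_k\le\alpha M\}\cap\BB_k$. This moves it by at most $Ck^2r_k$.
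\end{itemize}
The resulting path $\gamma_{i+1}$ is within $k^5r_k$ of $\gamma_i$. It stays at distance at least $k^3r_k/2$ from $\cD$, and $F_k>\alpha M$ along it.

Let $x\in\gamma_{i+1}$ and $y\in B(x,(k')^{10}r_{k'})$. Then $y\in\cN$, and $F_k(y)\ge\alpha M-k^{0.6}$ by \eqref{E:modulus}. The second part of Proposition~\ref{P:coupling} and the bound $Y(y)\ge\beta^2k^2$ give
\[
Y'(y)\ge(1-k^{-4})Y(y)+\tfrac12\kappa\alpha M\sqrt{Y(y)}\ge(1-k^{-4})\beta^2k^2+3\beta^2kM\ge\beta^2(k+M)^2 .
\]
Moreover $Y(y)=(1+O(e^{-cM}))Y(x)$, by the Lipschitz bound on $\log Y$. So the first part of Proposition~\ref{P:coupling} gives the other two conditions in \eqref{E:good} at level $k'$. Hence every point of $\gamma_{i+1}$ is $k'$-good for $\nu_{i+1}$.

For large $k_0$, the failure probabilities in Steps 1 and 2 sum to less than $1/4$, and so do the displacements. The paths therefore stay in $B(0,2)$, and $\gamma_I$ has diameter at least $3/2$.

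\medskip\noindent\textbf{Step 3: Unit balls.}
Return to the original units, and write $k=k_I$. The measure $\nu_{I+1}$ is the $(q,1)$-successor of $\nu_I$, where $L^{-6M}\le q\le L^{-2M}$. Let $z\in\Z^4$ be within distance $2$ of the dilated path $R\gamma_I$. Since $G_q\ge\ka_k$,
\[
\E\bigl[\nu_{I+1}(B(z,1))\mid\nu_I\bigr]\ge cY(z)\ge c\beta^2k^2 .
\]
Apply Lemma~\ref{L:bernstein} with $t=k\log k$, and take a union bound over at most $CR^4\le e^{Ck}$ points. With probability tending to one, every such $z$ satisfies $\cL(B(z,1))\ge c\beta^2k^2/2\ge c'(\log R)^2$. These points form a connected subset of $\Z^4$ of diameter at least $R$, which proves the proposition with $a_1=8c'$. \qed

\subsection{Proof of Theorem~\ref{T:bbm}, second part}

Fix $D\ge1$. The probability that some particle leaves $B(0,DR)$ is at most $C(DR)^{-2}$ \cite[Section 2]{BHJ}. The conditional probability given $\zeta>R^2$ is thus at most $CD^{-2}$. As $D$ is arbitrary, it suffices to count the thick points $z\in B(0,DR+1)$ for the process killed outside $B(z,3DR)$.

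Translate $z$ to the origin, and let $w(x)=\E_xe^{\lambda\cL(B(0,1))}-1$ for the killed process. This is the minimal nonnegative solution of
\[
-\tfrac12\Delta w=\lambda\mathbf 1_{B(0,1)}(1+w)+\tfrac12w^2
\]
with zero boundary values. It is the increasing limit of the Picard iterates started from $0$, so it lies below every nonnegative supersolution.

Fix a small $\eps>0$, put $b=2-\eps$ and $\tau=(1+\eps)\log R$, and define
\[
\bar w(x)=\frac{b}{|x|^2(\tau-\log|x|)}\quad(|x|\ge1),\qquad\bar w(x)=\frac b\tau+\Bigl(\frac b\tau-\frac b{2\tau^2}\Bigr)(1-|x|^2)\quad(|x|\le1).
\]
This function is $C^1$. For $1<|x|<3DR$, the quantity $s=\tau-\log|x|$ tends to infinity with $R$, and
\[
-\Delta\bar w=|x|^{-4}\Bigl(\frac{2b}{s^2}-\frac{2b}{s^3}\Bigr)\ge\bar w^2 .
\]
In the unit ball, $-\frac12\Delta\bar w=(1+o(1))4b/\tau$. So for large $R$, $\bar w$ is a supersolution when $\lambda=4b(1-\eps)/\tau$.

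By Markov's inequality, $z$ is $a$-thick with probability at most
\[
\frac{\bar w(z)}{e^{\lambda a(\log R)^2/8}-1}\le C(1+|z|)^{-2}R^{-a(1-3\eps)} .
\]
Summing over $z$ and dividing by $\P(\zeta>R^2)$ bounds the conditional expectation of the number of thick points by $CD^2R^{4-a(1-3\eps)}$. Another application of Markov's inequality proves the bound on $\#\cT_R(a)$. The last assertion follows because $\Delta_R(a)\le\#\cT_R(a)$. \qed

\end{document}
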